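\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{assumption}{Assumption}

\newcommand{\F}{\mathbb{F}}
\newcommand{\LPN}{\mathrm{LPN}}
\newcommand{\BSC}{\mathrm{BSC}}
\newcommand{\Ber}{\mathrm{Ber}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Lower Bounds for Decoding Random LDPC Codes\\ from Learning Parity with Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
As their degrees grow, random $(d_v,d_c)$-regular LDPC codes approach capacity under maximum likelihood decoding, while every known efficient decoder corrects a vanishing fraction of errors. Earlier lower bounds explain this for particular algorithms, such as belief propagation and LP/SDP hierarchies. We give a reduction from the standard (dense) Learning Parity with Noise problem, LPN, which applies to all decoders. It turns $n$ LPN samples of dimension $\Theta(d_c\log n)$ into a noisy codeword of a random regular LDPC code of length $n$. Assuming that the known algorithms for LPN are optimal up to a constant in the exponent, we obtain the following for codes of constant rate with $d_c\le\sqrt n$.
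\begin{itemize}
\item If $d_c=\omega(\log\log n)$, no polynomial-time decoder corrects any constant fraction of random errors. It cannot even lower the bit error rate by a constant.
\item For these degrees, the largest rate that can be decoded in polynomial time on a symmetric channel is exactly the probability that the channel delivers a bit with certainty.
\item If $d_c=n^{\Omega(1)}$, the largest noise rate that can be decoded in polynomial time is $\Theta(\log n/d_c)$.
\item Whatever the degrees, polynomial-time decoding stays $1/(\log n)^{O(1)}$ away from the capacity of the binary symmetric channel.
\end{itemize}
The proof plants a given random linear code inside an LDPC code by rounds of \emph{edge switches}. Each round is found by Gaussian elimination and leaves the distribution of the graph exactly unchanged. For fixed degrees we get only a doubly exponential lower bound on the dependence of the decoder on $d_c$. Superpolynomial hardness in that case remains open.
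\end{abstract}

\tableofcontents

\section{Introduction}

A $(d_v,d_c)$-regular low-density parity-check (LDPC) code is defined by a bipartite graph with $n$ variables of degree $d_v$ and $m$ parity checks of degree $d_c$. Its design rate is $R=1-d_v/d_c$. Gallager~\cite{Gal62} introduced these codes and studied the case where the graph is random. If the rate is held fixed and the degrees grow, the random code approaches the capacity of the binary symmetric channel $\BSC(p)$ under maximum likelihood (ML) decoding~\cite{Gal62,MB01}.

Efficient decoders behave in the opposite way. Bit flipping~\cite{SS96} and linear programming~\cite{FWK05,FMS07} correct an $\Omega(1/d_c)$ fraction of errors, and the threshold of belief propagation tends to zero as the degrees grow~\cite{BM02}. Ghazi and Lee~\cite{GL14} showed that stronger convex relaxations do not close this gap. A linear number of rounds of the Sherali--Adams hierarchy corrects only an $O(1/d_c)$ fraction of errors, and so does the Lasserre hierarchy for infinitely many $d_c$.

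The question behind that work is whether \emph{any} polynomial-time algorithm decodes random regular LDPC codes near capacity. Hierarchy lower bounds do not settle it. Indeed, building on the recent refutation of the Exponential Time Hypothesis, Silas~\cite{Sil26} list decodes Gallager's codes up to capacity in time $2^{O(n/\sqrt{\log n})}$, which is less than the cost of a linear number of rounds. He asks whether polynomial time is possible. The NP-hardness of decoding~\cite{BMvT78} does not settle it either, since it concerns worst-case codes and received words. To our knowledge, the hardness of decoding random LDPC codes has not been derived from a standard average-case assumption. Cryptographic constructions that use it postulate it separately (see, e.g., \cite{BCGI18}).

We derive it from Learning Parity with Noise~\cite{BFKL93}, for all degrees that grow faster than $\log\log n$. In $\LPN(k,\eta)$ one must find a uniformly random secret $s\in\F_2^k$ from samples $(a,\ip as+\xi)$, where $a\in\F_2^k$ is uniform and $\xi\sim\Ber(\eta)$. We call the problem \emph{$T$-hard} if no randomized circuit of size $T$ finds $s$ with probability at least $1/T$. The best known running times are $2^{O(k/\log k)}$ for constant noise~\cite{BKW03} and $2^{O(\eta k)}\poly(k)$ for low noise~\cite{Pra62}. Our reductions are unconditional. To state their consequences, we assume that these running times cannot be substantially improved.

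\begin{assumption}\label{as:const}
For every constant $\eta\in(0,1/2)$, $\LPN(k,\eta)$ is $2^{\Omega(k/\log k)}$-hard.
\end{assumption}

\begin{assumption}\label{as:low}
For every $K$ there is $B$ such that $\LPN(k,\eta)$ is $k^K$-hard for all large $k$ and all $\eta\in[B\log k/k,\,1/2]$.
\end{assumption}

We use the same ensemble as~\cite{GL14}, in which the sockets of the variables are matched to those of the checks by a uniformly random bijection. We fix a constant $\beta>0$ and always assume that
\begin{equation}\label{eq:adm}
\beta\le R\le 1-\beta \qquad\text{and}\qquad d_c\le\sqrt n .
\end{equation}
A decoder is a randomized circuit that receives the graph and the channel output for a uniformly random codeword. Probabilities include the choice of the graph.

\begin{theorem}[Lower bounds on the binary symmetric channel]\label{thm:bsc}
Suppose that Assumption~\ref{as:const} holds. For all $p\in(0,1/2)$ and $\delta>0$ there are $c_0,c_1>0$ such that the following is true for all large $n$. A decoder for the random $(d_v,d_c)$-LDPC code on $\BSC(p)$ that finds the codeword with probability at least $n^{-1/2}$, or that has bit error rate at most $p-\delta$, has size at least
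\[
n^{\,c_0d_c/\log(d_c\log n)\,-\,c_1}.
\]
This is superpolynomial whenever $d_c=\omega(\log\log n)$.
\end{theorem}

Bit error rate $p$ is achieved by returning the received word. So in this range of degrees the code is useless to an efficient receiver, although ML decoding works at every rate below capacity (Claim~\ref{cl:ml}). Weaker assumptions give the same conclusion for larger degrees. If constant-noise LPN is $2^{k^\mu}$-hard, it holds for $d_c=\omega((\log n)^{1/\mu-1})$. If LPN is merely superpolynomially hard, it holds for $d_c=n^{\Omega(1)}$.

No such result can hold on the erasure channel, where Gaussian elimination is an ML decoder. The next theorem says that this is the only exception. For a binary-input memoryless symmetric channel $W$, let $z(W)$ be the probability that the output determines the input with certainty. It is zero for the binary symmetric and Gaussian channels.

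\begin{theorem}[The efficiently decodable rates]\label{thm:bms}
Fix $W$ and $R\in(0,1)$, and let $d_c=\omega(\log\log n)$.
\begin{itemize}
\item If $R<z(W)$, Gaussian elimination finds the codeword with probability $1-o(1)$.
\item If $R>z(W)$ and Assumption~\ref{as:const} holds, every polynomial-size decoder finds the codeword with probability $o(1)$.
\end{itemize}
\end{theorem}

For polynomially large degrees we locate the noise threshold up to constant factors. The first item below is essentially Gallager's analysis (see also~\cite{Til18}), and the second is new.

\begin{theorem}[Lower bounds at low noise]\label{thm:low}
Fix $\mu>0$, let $d_c\ge n^\mu$, and consider $\BSC(p)$.
\begin{itemize}
\item If $p\le(\ln d_v)/(16d_c)$, one round of majority voting finds the codeword with probability $1-o(1)$.
\item If Assumption~\ref{as:low} holds, then for every $K$ there is $B$ such that, for large $n$ and $B\log n/d_c\le p<1/2$, no decoder of size $n^K$ finds the codeword with probability $n^{-1/2}$.
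\end{itemize}
\end{theorem}

Theorem~\ref{thm:bsc} also says something about small degrees. Let $h$ be the binary entropy function.

\begin{cor}\label{cor:gap}
Suppose that Assumption~\ref{as:const} holds, and fix $p\in(0,1/2)$ and $K$. Consider decoders for $\BSC(p)$ that find the codeword with probability at least $1/2$.
\begin{enumerate}
\item[(i)] For any degrees satisfying~\eqref{eq:adm}, such a decoder of size $n^K$ exists only if $1-h(p)-R\ge(\log n)^{-O(1)}$.
\item[(ii)] Fix $R$. If for every fixed $d_c$ there is such a decoder of size $f(d_c)\,n^K$ at all lengths $n\ge f(d_c)$, then $f(d_c)\ge 2^{2^{\Omega(d_c)}}$.
\end{enumerate}
\end{cor}

In contrast, polar codes are decoded in polynomial time at a gap of $n^{-\Omega(1)}$ from capacity~\cite{GX15}. We stress that we do not prove superpolynomial hardness for a fixed pair $(d_v,d_c)$, the setting in which the bounds of~\cite{GL14} are stated. Section~\ref{sec:conclusion} explains the obstacle.

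The closest earlier work is that of Bangachev, Bresler, Tiegel and Vaikuntanathan~\cite{BBTV25}, which follows Jain, Lin and Saha~\cite{JLS24}. They reduce LPN to \emph{sparse} LPN, which is the decoding problem for a sparse \emph{generator} matrix, and they use essentially Assumption~\ref{as:const}. We borrow two of their ideas. One is that the positions of $d$ nonzero entries can carry about $d\log n$ bits of a dense equation. The other is to hide the secret by adding a random codeword. Their reduction treats each equation separately, and every output equation has a noise bit of its own. In an LDPC code all checks hold exactly, and every noise bit is shared by $d_v$ of them. Christ and Gunn~\cite{CG24} also apply LPN to a small subcode of a code with sparse checks. There the checks are a secret key and are sampled before the subcode. We must find the checks for a given subcode and show them to the decoder.

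\subsection{Proof Techniques}

We want to give each variable $i$ a \emph{label} $g_i\in\F_2^k$ so that the labels around every check sum to zero. Then $(\ip{g_i}s)_i$ is a codeword for every $s$. If $g_i$ is the vector of an LPN sample, that sample is a noisy observation of the $i$-th bit. We cannot use LPN vectors for all the labels, because finding short linear dependencies among them would already break LPN.

Instead, we use that a noisy channel can be simulated by erasing a small fraction of the bits. An erased bit needs no observation, so we are free to choose its label. The erased variables get highly structured labels, and we rewire their edges until they cancel the LPN vectors at every check.

The rewiring must produce a uniformly random regular graph. We start from one and cut the labels into $b=\Theta(\log n)$ blocks of $r=\Theta(d_c)$ bits. In round $\ell$ we pair up sockets of erased variables whose labels differ only in block $\ell$. Exchanging the checks attached to a pair is a \emph{switch}, a standard move on regular graphs~\cite{Wor99}. The effect of a set of switches on the label sums is linear, so we can sample a uniformly random set that clears block $\ell$ at all checks. The main observation is that the sums to be cleared are themselves uniform, because they contain the LPN vectors. Hence the set of switches is uniform among \emph{all} sets, and is independent of the graph. The graph therefore keeps exactly its original distribution.

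Two more ideas are needed when $d_c$ is much smaller than $\log n$. First, some checks then have too few erased neighbors to be repaired. We remove them by a peeling process that gives label zero to all their neighbors. Second, the linear system of a round must be solvable for every right-hand side. We split the erased variables into $\Theta(d_c)$ classes, and take the label differences of the classes to be the columns of a generator matrix of a good code. Solvability then follows from the connectivity of one random graph per class, even though a check may miss a constant fraction of the classes. This is what makes $k$ as large as $\Theta(d_c\log n)$.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:plant} shows how to plant a random code in a random LDPC code. Section~\ref{sec:decoding} deduces the lower bounds, for constant noise in Section~\ref{sec:const} and for low noise in Section~\ref{sec:low}. Appendix~\ref{app:graphs} proves three lemmas on random graphs, and Appendix~\ref{app:dec} analyzes the decoders that our lower bounds are compared with.

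\section{Preliminaries}\label{sec:prelim}

We write $d=d_c$, and $\log$ has base $2$. The length $n$ is large in terms of $\beta$, and implicit constants may depend on $\beta$. We ignore the exponentially small errors caused by sampling with finite precision.

\paragraph{Random LDPC Codes.}
Each of the $n$ variables has $d_v$ sockets, and each of the $m=nd_v/d$ checks has $d$ sockets. By~\eqref{eq:adm}, $\beta n\le m\le(1-\beta)n$. A \emph{wiring} $\pi$ is a bijection from the variable sockets to the check sockets, and we view it as a bipartite multigraph. The matrix $H(\pi)\in\F_2^{m\times n}$ records the parity of the number of edges between each check and each variable. The random code is $\ker H(\pi)$ for a uniform $\pi$. The following well-known fact is proved in Appendix~\ref{app:dec} in a form that allows growing degrees.

\begin{claim}\label{cl:ml}
Fix $p\in(0,1/2)$ and $R<1-h(p)$. If $d$ exceeds a suitable constant, ML decoding on $\BSC(p)$ succeeds with probability $1-o(1)$.
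\end{claim}

\paragraph{Channels.}
A binary-input memoryless symmetric channel $W$ is equivalent to the following one~\cite[Chapter~4]{RU08}. Draw $P\in[0,1/2]$ from a fixed distribution, flip the input with probability $P$, and reveal $P$ with the result. We assume that $P$ can be sampled efficiently. In this form $z(W)=\Pr[P=0]$.

For $\theta+\eps\le1$, let $Q_{\theta,\eps,\eta}$ be the channel that sends its input through $\BSC(\eta)$ with probability $\theta$, erases it with probability $\eps$, and otherwise delivers it intact. The receiver is told which case occurred.

\paragraph{The Goldreich--Levin Theorem.}
Suppose that a function $\F_2^k\to\F_2$ agrees with $\ip{\cdot}s$ on at least a $1/2+\delta$ fraction of the inputs. With oracle access to it, one can compute in time $\poly(k/\delta)$ a list that contains $s$ with probability at least $1/2$~\cite{GL89}.

\paragraph{Spread Vectors.}
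Let $r=\lfloor q/10\rfloor$. We call $v_1,\dots,v_q\in\F_2^r$ \emph{spread} if every nonzero $w\in\F_2^r$ has $\ip w{v_j}=1$ for at least $q/4$ indices $j$. By Hoeffding's inequality, uniformly random vectors fail to be spread with probability at most $2^re^{-q/8}\le e^{-q/20}$. If $q\le20\ln n$, the property can be tested in time $\poly(n)$. So for any $10\le q\le n$ we can find spread vectors in time $\poly(n)$ with probability $1-O(1/n)$.

\paragraph{Random Matchings.}
The next two lemmas are first moment computations, carried out in Appendix~\ref{app:graphs}.

\begin{lemma}\label{lem:parity}
For every $\gamma\in(0,1/2]$ there is $D_0$ such that the following holds for $D_0\le D\le N^{2/3}$. Take $N$ columns with $D$ sockets each. Match these sockets by a uniformly random bijection to $ND$ other sockets, which are partitioned into rows of size at least $\gamma D$. Let $\mathcal S$ be a family of at most $2^{(1-\gamma)N}$ nonempty sets of rows, each having at most $(1-\gamma)ND$ sockets in total. With probability $1-O_\gamma(N^{-2})$, no member of $\mathcal S$ sends an even number of edges to every column, and none sends an odd number to every column.
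\end{lemma}

\begin{lemma}\label{lem:conn}
There is an absolute constant $t\ge4$ with the following property. Let $N$ sockets be partitioned into vertices, each having at least $t$ sockets. Choose a uniformly random partial matching of the sockets that leaves exactly $U\le N^{0.9}$ of them unmatched. The resulting multigraph on the vertices is connected with probability $1-O(N^{-2})$.
\end{lemma}

\section{Planting a Random Code in a Random LDPC Code}\label{sec:plant}

Let $C=C(\beta)$ be a large constant. In this section the reals $\theta,\eps$ and the integers $q,r,b,k$ satisfy
\begin{equation}\label{eq:par}
\begin{gathered}
\theta\ge\frac{d_v}d+\frac\beta2,\qquad \theta+\eps\le1,\qquad C\log d\le q\le\frac{\eps d}C,\\
r=\lfloor q/10\rfloor,\qquad 1\le b\le\frac{\log n}{10},\qquad k=rb.
\end{gathered}
\end{equation}
In particular $q\ge C$ and $d\ge C^2$. We view $\F_2^k$ as $b$ blocks of length $r$. For $u\in\F_2^b$ and $v\in\F_2^r$ we write $u\otimes v=(u_1v,\dots,u_bv)$.

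Every variable independently receives a \emph{role}. It is a \emph{sample} variable with probability $\theta$, a \emph{switch variable of class $j$} with probability $\eps/q$ for each $j\in[q]$, and \emph{idle} otherwise. Different classes count as different roles. Every variable $i$ also receives an independent uniform \emph{address} $u_i\in\F_2^b$.

\begin{theorem}\label{thm:plant}
There is a randomized $\poly(n)$-time algorithm whose input consists of spread vectors $v_1,\dots,v_q\in\F_2^r$ and vectors $a_1,\dots,a_n\in\F_2^k$. It draws roles and addresses as above, and outputs a wiring $\pi$, a set $I$ of variables, and a matrix $G\in\F_2^{n\times k}$ with rows $g_i$. If the $a_i$ are independent and uniform, then:
\begin{enumerate}
\item[(i)] The wiring $\pi$ is exactly uniform, and is independent of the roles and addresses.
\item[(ii)] With probability $1-O(1/n)$ the algorithm \emph{succeeds}, in the following sense. We have $H(\pi)G=0$, and $G$ has rank $k$. We have $|I|\le n/d^3$, and $I=\emptyset$ if $q\ge3\log n$. There is a known switch variable $i_0$ such that for all $i\ne i_0$,
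\begin{equation}\label{eq:labels}
g_i=\begin{cases}
a_i&\text{if $i\notin I$ is a sample variable,}\\
u_i\otimes v_j&\text{if $i\notin I$ is a switch variable of class $j$,}\\
0&\text{if $i\in I$ or $i$ is idle.}
\end{cases}
\end{equation}
\end{enumerate}
\end{theorem}

The algorithm starts from a uniform wiring $\pi_0$, independent of everything else. It first peels this wiring and then switches it.

\subsection{Peeling}

Let $t$ be the constant of Lemma~\ref{lem:conn}. Initially all variables and checks are \emph{active}. An active check is \emph{weak} if at least one of the following holds:
\begin{itemize}
\item it has fewer than $\theta d/2$ edges to active sample variables;
\item for more than $q/50$ classes $j$, it has fewer than $t$ edges to active variables of class $j$.
\end{itemize}
As long as there is a weak check, we deactivate the first one together with all its neighbors. At the end, let $I$ be the set of inactive variables, $A$ the set of active checks, and $L$ the set of active sample variables. All edges of an active variable lead into $A$. The next lemma is proved in Appendix~\ref{app:graphs}.

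\begin{lemma}\label{lem:peel}
With probability $1-O(1/n)$, we have $|A|\ge m/2$, $|I|\le n/d^3$ and $|L|\ge m+\beta n/4$, some variable of class $1$ is active, and $I=\emptyset$ if $q\ge3\log n$.
\end{lemma}

Peeling reveals little about the edges of the active variables.

\begin{lemma}\label{lem:resample}
Fix the roles, and let $I$ be the set of inactive variables for $\pi_0$. Suppose that $\pi'$ agrees with $\pi_0$ on the sockets of $I$, and that at every check socket the two wirings have variables of the same role. Then peeling runs identically on $\pi'$ and $\pi_0$. At the end, every check has the same number of edges to active variables of each role in both wirings.
\end{lemma}

\begin{proof}
Suppose that the two runs agree up to some step. At any check, the number of edges to active variables of a given role is the number of sockets of that role, minus the number of edges from variables of that role deactivated so far. Both numbers are the same in the two wirings. So the same check is deactivated next. Its neighbors in $\pi_0$ all belong to $I$, hence it has the same neighbors in $\pi'$.
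\end{proof}

For a variable $i$, let $H_i\in\F_2^A$ be the $i$-th column of $H(\pi_0)$ restricted to $A$.

\begin{lemma}\label{lem:rank}
With probability $1-O(1/n)$, the only $w\in\F_2^A$ for which $\ip w{H_i}$ takes the same value for all $i\in L$ are the two constant vectors.
\end{lemma}

\begin{proof}
Condition on the roles, on $I$ and its edges, and on the role at every check socket. These data determine whether the conclusion of Lemma~\ref{lem:peel} holds, and we assume that it does. By Lemma~\ref{lem:resample}, the edges of $L$ form a uniform bijection onto the remaining check sockets of role ``sample''. Each check of $A$ has at least $\theta d/2\ge\beta d_v/2$ of these sockets, and the other checks have none.

Apply Lemma~\ref{lem:parity} with columns $L$, rows $A$, $D=d_v$ and $\gamma=\beta/4$. Let $\mathcal S$ consist of the nonempty subsets of $A$ that have at most half of the sockets. This is allowed because $|A|\le m\le(1-\beta/4)|L|$. If a nonconstant $w$ had the stated property, so would its complement, since all columns $H_i$ with $i\in L$ have the same parity. One of the two is the indicator of a member of $\mathcal S$.
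\end{proof}

\subsection{Switching}

Let $A_j$ be the set of active checks that have at least $t$ edges to active variables of class $j$. Call the class $j$ \emph{usable} if $j\ne1$ and $|A_j|\ge|A|/2$. Each active check lies outside at most $q/50$ of the sets $A_j$. By averaging, at most $q/25+1$ classes are not usable. Since $2q/50+q/25+1<q/4$,
\begin{equation}\label{eq:common}
\text{any two checks of $A$ lie together in $A_j$ for more than $3q/4$ usable classes $j$.}
\end{equation}

For a usable class $j$, the edges between $A_j$ and the active variables of class $j$ are called \emph{free}. Let $V_j$ and $V'_j$ be the sets of their variable sockets and check sockets. The \emph{frame} consists of the roles, the addresses, the sets $I$ and $A$, the sets $V_j$ and $V'_j$, and all edges that are not free. Let $\Omega$ be the set of wirings obtained by completing the frame with an arbitrary bijection $V_j\to V'_j$ for each usable $j$. By Lemma~\ref{lem:resample}, every wiring in $\Omega$ has the same frame. Therefore
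\begin{equation}\label{eq:omega}
\text{given the frame, $\pi_0$ is uniform on $\Omega$.}
\end{equation}

A variable socket inherits the address of its variable. For each usable $j$ and each $\ell\in[b]$, use a fixed rule to choose a maximal matching $M_{j,\ell}$ on $V_j$ in which matched sockets have addresses that differ exactly in coordinate $\ell$. These matchings depend only on the frame. Call the frame \emph{good} if the conclusions of Lemmas~\ref{lem:peel} and~\ref{lem:rank} hold, and every $M_{j,\ell}$ leaves at most $|V_j|^{0.9}$ sockets unmatched.

\begin{lemma}\label{lem:good}
The frame is good with probability $1-O(1/n)$.
\end{lemma}

\begin{proof}
Only the last condition is new. Fix $\pi_0$ and the roles so that $|A|\ge m/2$. This fixes each $V_j$, and $|V_j|\ge t|A|/2\ge m$. The addresses are still independent and uniform. For two addresses $u,u'$, the difference between the numbers of sockets of $V_j$ with these addresses is a sum of independent terms of mean zero, one for each variable. The term of a variable is bounded by its number of sockets in $V_j$, and the squares of these numbers sum to at most $d|V_j|$. By Hoeffding's inequality, all these differences are at most $\sqrt{d|V_j|}\log n$ with probability $1-n^{-\omega(1)}$. The number of unmatched sockets is then at most $2^b\sqrt{d|V_j|}\log n\le n^{0.35}|V_j|^{1/2}\log n\le|V_j|^{0.9}$.
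\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plant}]
If the frame is not good, the algorithm outputs $\pi=\pi_0$ and $G=0$, and fails. Suppose that it is good.

\paragraph{Labels.}
Let $i_0$ be the first active variable of class $1$. Define $g_i$ by~\eqref{eq:labels} for $i\ne i_0$, and let $g_{i_0}=\sum_{i\ne i_0}g_i$. For every $\pi'\in\Omega$, the rows of $H(\pi')G$ outside $A$ vanish, because an inactive check has only inactive neighbors. The sum of all rows is $d_v\sum_ig_i=0$. So each block of $H(\pi')G$, restricted to $A$, lies in
\[
Z=\Big\{z\in(\F_2^r)^A:\ \sum_{\alpha\in A}z_\alpha=0\Big\}.
\]
Let $z_1,\dots,z_b\in Z$ be the blocks of $H(\pi_0)G$.

We claim that, given the frame and $\pi_0$, the $z_\ell$ are independent and uniform on $Z$. The $\nu$-th column of $H(\pi_0)G$, restricted to $A$, is a fixed vector of even weight plus
\[
\sum_{i\in L}a_{i,\nu}\,(H_i+H_{i_0}).
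\]
The vectors $H_i+H_{i_0}$ have even weight. By Lemma~\ref{lem:rank}, only constant vectors are orthogonal to all of them, so they span the space of even-weight vectors. The bits $a_{i,\nu}$ are independent and uniform. Hence the $k$ columns are independent uniform vectors of even weight, as claimed.

\paragraph{Rounds.}
For $\ell=1,\dots,b$ we construct $\pi_\ell\in\Omega$ from $\pi_{\ell-1}$. Let $M_\ell=\bigcup_jM_{j,\ell}$. Switching a pair in $M_\ell$ means exchanging the check sockets attached to its two members. Suppose that the pair has class $j$ and is attached to the checks $\alpha,\alpha'$. The labels of its two variables differ by $v_j$ in block $\ell$ and agree elsewhere. So the switch adds $v_j$ to block $\ell$ of row $\alpha$ and of row $\alpha'$ of $HG$, and changes nothing else. The pairs are disjoint, so the effect of a set $x\in\F_2^{M_\ell}$ of switches is given by a linear map
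\[
\Phi_\ell:\F_2^{M_\ell}\to Z,
\]
which depends on the frame and on $\pi_{\ell-1}$. If $\Phi_\ell$ is onto, choose $x_\ell$ uniformly from $\Phi_\ell^{-1}(z_\ell)$ by Gaussian elimination. Otherwise choose $x_\ell$ uniformly from $\F_2^{M_\ell}$. Apply the switches $x_\ell$ to obtain $\pi_\ell$. The output is $\pi=\pi_b$. Round $\ell$ affects only block $\ell$, so $H(\pi)G=0$ if every $\Phi_\ell$ is onto.

\paragraph{The distribution of the wiring.}
Condition on the frame, on $\pi_0$ and on $x_1,\dots,x_{\ell-1}$. This determines $\Phi_\ell$. The earlier choices used only $z_1,\dots,z_{\ell-1}$ and fresh coins, so $z_\ell$ is still uniform on $Z$. Under a surjective linear map, a uniform preimage of a uniform point is uniform. So in both cases $x_\ell$ is uniform on $\F_2^{M_\ell}$.

It follows that, given the frame, $(x_1,\dots,x_b)$ is independent of $\pi_0$. Each fixed value of $x_\ell$ acts as a permutation of $\Omega$. By~\eqref{eq:omega}, every $\pi_\ell$ is uniform on $\Omega$ given the frame. Thus $\pi$ and $\pi_0$ have the same joint distribution with the frame, which includes the roles and addresses. This proves~(i).

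\paragraph{Solvability.}
For a usable $j$, the wiring $\pi_{\ell-1}$ carries $M_{j,\ell}$ to a partial matching of $V'_j$, and hence to a multigraph $\Gamma_{j,\ell}$ on $A_j$. Since $\pi_{\ell-1}$ is uniform on $\Omega$, this partial matching is uniform among those of its size. By Lemma~\ref{lem:conn}, $\Gamma_{j,\ell}$ is connected with probability $1-O(n^{-2})$. There are at most $qb\le n$ such graphs, so all are connected with probability $1-O(1/n)$.

Assume that they are, and let $w\in(\F_2^r)^A$ be orthogonal to the image of $\Phi_\ell$. Then $\ip{w_\alpha+w_{\alpha'}}{v_j}=0$ for every edge $\alpha\alpha'$ of $\Gamma_{j,\ell}$, and by connectivity for all $\alpha,\alpha'\in A_j$. By~\eqref{eq:common}, for any $\alpha,\alpha'\in A$ the vector $w_\alpha+w_{\alpha'}$ is orthogonal to more than $3q/4$ of the $v_j$. As the $v_j$ are spread, $w_\alpha=w_{\alpha'}$. So $w$ is constant, which means that $w\in Z^\perp$. Hence $\Phi_\ell$ is onto.

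Finally, $L$ is independent of the $a_i$, and $|L|\ge\beta n$ while $k\le\sqrt n\log n$. So the rows $a_i$ with $i\in L$ span $\F_2^k$ except with probability $2^{k-|L|}$. This proves~(ii).
\end{proof}

\section{Decoding Random $(d_v,d_c)$-LDPC Codes}\label{sec:decoding}

We now feed LPN samples $(a_i,f_i)$, where $f_i=\ip{a_i}s+\xi_i$, to Theorem~\ref{thm:plant}. The planting algorithm sees only the vectors $a_i$, so its output is independent of the secret and of the noise. We then draw a uniform $c'\in\ker H(\pi)$ and define
\begin{equation}\label{eq:c}
c=\begin{cases}c'+Gs&\text{if the planting succeeds,}\\ c'&\text{otherwise.}\end{cases}
\end{equation}
Given everything except $c'$, the word $c$ is a uniform codeword. The reduction does not know $c$. When the planting succeeds, it can compute $s$ from $c$ by Gaussian elimination.

\subsection{Constant Noise}\label{sec:const}

\begin{theorem}\label{thm:sim}
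Let $\theta\ge d_v/d+\beta/2$, $\theta+\eps\le1$ and $\eps d\ge2C^2\log d$. There is $k=\Theta(\eps d\log n)$ such that the following holds for every $\eta$. From $n$ samples of $\LPN(k,\eta)$ one can compute in time $\poly(n)$ a tuple $(\pi,y,c',G)$ such that $G$ has rank $k$ with probability $1-O(1/n)$, and $(\pi,\,c'+Gs,\,y)$ is within statistical distance $O(1/n)$ of a uniform wiring, a uniform codeword, and the output of $Q_{\theta,\eps,\eta}$ on that codeword.
\end{theorem}

\begin{proof}
Take $q=\lfloor\eps d/C\rfloor$ and $b=\lfloor(\log n)/10\rfloor$, find spread vectors, and run Theorem~\ref{thm:plant}. The role of a variable determines which case of the channel occurs there.
\begin{itemize}
\item For a sample variable $i\notin I$, let $y_i=c'_i+f_i$.
\item For a sample variable $i\in I$, let $y_i$ be $c'_i$ plus a fresh $\Ber(\eta)$ bit.
\item For a switch variable, erase the bit.
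\item For an idle variable, let $y_i=c'_i$.
\end{itemize}
By Theorem~\ref{thm:plant}(i), the roles are independent of $\pi$ and have the correct distribution. The noise bits used at the sample variables are independent $\Ber(\eta)$ bits, independent of $\pi$, the roles and $c$. So these roles and noise bits define an exact run of $Q_{\theta,\eps,\eta}$ on the uniform codeword $c$ of~\eqref{eq:c}. If the planting succeeds, then $c=c'+Gs$, and by~\eqref{eq:labels} the output of this run is $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bsc}]
Let $\eps=\min\{\beta/2,\,p,\,\delta/4\}$, $\theta=1-\eps$ and $\eta=(p-\eps/2)/\theta$. Then $\eta$ is a constant in $(0,1/2)$. If we fill the erasures of $Q_{\theta,\eps,\eta}$ with random bits and forget which case occurred, we get exactly $\BSC(p)$. We may assume that $d$ exceeds any given constant, since otherwise the bound is trivial. Theorem~\ref{thm:sim} then applies with $k=\Theta(d\log n)$.

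We show that a decoder of size $T$ yields a circuit of size $T\cdot\poly(n)$ that solves $\LPN(k,\eta)$ with probability $1/\poly(n)$. Assumption~\ref{as:const} then gives
\[
T\cdot\poly(n)\ge2^{\Omega(k/\log k)}=n^{\Omega(d/\log(d\log n))},
\]
which is the theorem. If the decoder finds the codeword with probability $n^{-1/2}$, we obtain $s$ with probability $n^{-1/2}-O(1/n)$, and we are done.

Suppose instead that its output $\hat c$ has bit error rate at most $p-\delta$. In the true experiment on $\BSC(p)$, choose a uniform position $i^*$. For $x\in\{0,1\}$, let $\phi_x$ be the probability that $\hat c_{i^*}\ne y_{i^*}$, given that the error at $i^*$ is $x$. Then $p(1-\phi_1)+(1-p)\phi_0\le p-\delta$. As $p<1/2$, this implies $p(\phi_1-\phi_0)\ge\delta$, and so $\phi_1-\phi_0\ge2\delta$. Now overwrite $y_{i^*}$ with a uniform bit before decoding. The error at $i^*$ becomes uniform and stays independent of the rest, so
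\[
\Pr[\hat c_{i^*}=c_{i^*}]=\tfrac12(\phi_1+1-\phi_0)\ge\tfrac12+\delta .
\]

This gives a predictor for $\ip as$, where $a\in\F_2^k$ is a uniform challenge. Run the reduction with $a_{i^*}=a$ and with LPN samples in the other positions. The bit $f_{i^*}$ is not needed, because $y_{i^*}$ is overwritten. Output $\hat c_{i^*}+c'_{i^*}$. Except with probability $\eps+d^{-3}+O(1/n)\le\delta/2$, the planting succeeds and $i^*$ is a sample variable outside $I$. In that case $c_{i^*}+c'_{i^*}=\ip as$. So the prediction is correct with probability at least $1/2+\delta/2$.

Fix the secret, the samples and all coins at random. With probability at least $\delta/4$, the resulting function of $a$ agrees with $\ip as$ on a $1/2+\delta/4$ fraction of the inputs. A random member of the Goldreich--Levin list then equals $s$ with probability $1/\poly(n)$.
\end{proof}

The statements after Theorem~\ref{thm:bsc} about weaker assumptions follow from the same proof, with the corresponding hardness in place of $2^{\Omega(k/\log k)}$. The reduction also gives pseudorandomness once $d$ is a large enough multiple of $\log n$. In that case $I=\emptyset$ with probability $1-O(1/n)$, and there are no idle variables. So if the bits $f_i$ are uniform, then $y$ is $O(1/n)$-close to a uniform word independent of $\pi$. Distinguishing a noisy codeword from a uniform word, given the graph, is therefore as hard as the decision version of $\LPN(k,\eta)$.

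\begin{proof}[Proof of Theorem~\ref{thm:bms}]
The first item is proved in Appendix~\ref{app:dec}. Let $R>z(W)$. Then $\Pr[P>0]>1-R$, so there is $p_0>0$ such that $\theta':=\Pr[P\ge p_0]>1-R$. Choose $\beta$ so small that~\eqref{eq:adm} holds and $\theta'\ge1-R+\beta$. Let $\eps=\min\{\beta/2,\,p_0\theta'\}$, $\theta=\theta'-\eps$ and $\eta=p_0/2$.

We can simulate $W$ from the output of $Q_{\theta,\eps,\eta}$. Fill the erasures with random bits, and remember only whether each position was delivered intact. A position is not intact with probability $\theta'$, and its error rate is then $(\theta\eta+\eps/2)/\theta'\le p_0$. At such a position, draw $P$ conditioned on $P\ge p_0$. At an intact position, draw $P$ conditioned on $P<p_0$. In both cases add independent noise to raise the error rate to $P$.

By Theorem~\ref{thm:sim}, a polynomial-size decoder for $W$ with success probability at least $n^{-1/2}$ solves $\LPN(k,\eta)$ with size and inverse success probability $\poly(n)$. Here $k=\Theta(d\log n)$, so $k/\log k=\omega(\log n)$. This contradicts Assumption~\ref{as:const}.
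\end{proof}

\subsection{Low Noise}\label{sec:low}

When $p$ is close to $\log n/d$, we cannot afford to erase a constant fraction of the bits. We observe the switch variables instead, by taking the vectors $v_j$ from LPN samples as well. The idea of letting the noise of a few samples take the place of the secret goes back to~\cite{ACPS09}.

\begin{theorem}\label{thm:simlow}
There is $C'=C'(\beta)$ such that, if $d\ge C'\log n$, the following holds for some $k=\Theta(d)$ and every $p\in(0,1/2)$. A decoder of size $T$ that finds the codeword on $\BSC(p)$ with probability at least $n^{-1/2}$ yields a circuit of size $T+\poly(n)$ that solves $\LPN(k,p)$ with probability $\Omega(1/n)$.
\end{theorem}

\begin{proof}
Take $\eps=\beta/2$, $\theta=1-\eps$, $q=\lfloor\eps d/C\rfloor$ and $b=1$, so that $k=r=\Theta(d)$. For large $C'$, conditions~\eqref{eq:par} hold and $q\ge20\ln n$. Draw $q$ extra samples $(v_j,f'_j)$, where $f'_j=\ip{v_j}s+\xi'_j$. The $v_j$ are spread with probability $1-O(1/n)$. Independently, by Markov's inequality, the weight of $\xi'$ satisfies $|\xi'|\le2pq$ with probability at least $1/2$. Fix $s$, $v$ and $\xi'$ with these two properties, and run Theorem~\ref{thm:plant}.

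Define an error vector $\zeta$ by $\zeta_i=\xi_i$ for a sample variable, and $\zeta_i=u_i\xi'_j$ for a switch variable of class $j$. By Theorem~\ref{thm:plant}(i), the triples (role, address, $\xi_i$) are independent of each other and of $\pi$. So $\zeta$ is independent of $(\pi,c)$, and its coordinates are independent bits of mean
\[
p'=\theta p+\frac{\eps|\xi'|}{2q}\le p .
\]
Thus $(\pi,c,c+\zeta)$ is an exact run of $\BSC(p')$.

If the planting succeeds, then $I=\emptyset$ and we know all but one bit of $c+\zeta$. Its $i$-th bit is $c'_i+f_i$ for a sample variable, and $c'_i+u_if'_j$ for a variable $i\ne i_0$ of class $j$. We guess the bit at $i_0$ and the number $|\xi'|\in\{0,\dots,q\}$ uniformly at random. We then add independent noise to raise the error rate from $p'$ to $p$, and call the decoder. This finds $c$, and hence $s$, with probability at least $(n^{-1/2}-O(1/n))/(2q+2)=\Omega(1/n)$.
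\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
The first item is proved in Appendix~\ref{app:dec}. For the second, apply Theorem~\ref{thm:simlow}. Since $k=\Theta(d)$ and $d\ge n^\mu$, the resulting circuit has size and inverse success probability at most $k^{K'}$, where $K'$ depends only on $K$ and $\mu$. The noise rate is $p\ge B\log n/d=\Omega(B\log k/k)$. For large $B$ this contradicts Assumption~\ref{as:low}.
\end{proof}

\subsection{The Gap to Capacity}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
(i) By Theorem~\ref{thm:bsc}, $d=O(\log\log n)$. We combine this with Gallager's argument that sparse checks cost rate~\cite{Gal62}. Let $\rho=(1-2p)^d\ge(\log n)^{-O(1)}$, and fix any wiring. Each bit of the syndrome $H\zeta$ of the error $\zeta$ equals $1$ with probability at most $(1-\rho)/2$. One bit of $\zeta$ affects at most $d$ bits of $H\zeta$. By the bounded differences inequality, $H\zeta$ has weight at most $(1/2-\rho/4)m$ with probability $1-o(1)$. There are at most $2^{m(1-\rho^2/8)}$ syndromes of such weight. Also, with probability $1-o(1)$, the error is a pattern whose probability is at most $2^{-nh(p)+n^{2/3}}$. For each received word, the decoder can be right about only one of the error patterns with that syndrome. Therefore
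\[
\tfrac12-o(1)\le2^{\,m(1-\rho^2/8)-nh(p)+n^{2/3}},
\]
and so $1-h(p)-R=m/n-h(p)\ge\beta\rho^2/8-O(n^{-1/3})\ge(\log n)^{-O(1)}$.

(ii) Choose a constant $\Lambda$ with $c_0\Lambda-c_1>K+2$. For large $d$, let $n$ be the least multiple of $d$ that exceeds $2^{2^{d/\Lambda}}$. The exponent in Theorem~\ref{thm:bsc} tends to $c_0\Lambda-c_1$ as $d$ grows. If $f(d)\le n$, there would be a decoder of size $n^{K+1}$, which is impossible. So $f(d)>n$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We showed that a random regular LDPC code can be made to contain a given random linear code of dimension $\Theta(d_c\log n)$ on most of its coordinates. Under the standard conjectures on LPN, this rules out all efficient decoders once the degrees exceed $\log\log n$ by an unbounded factor.

The main open problem is superpolynomial hardness for fixed degrees. Our approach stops at $\log\log n$ for a concrete reason. The graph has only $O(d_c\log n)$ bits of entropy per check, and we spend one bit per check on each dimension of the planted code. For $d_c=O(\log\log n)$, LPN in that dimension is solved in time $\poly(n)$ by the algorithm of~\cite{BKW03}. So a different source of hardness seems necessary. It would also be interesting to extend Theorem~\ref{thm:low} to smaller degrees, and to show that the noise threshold of belief propagation is the exact computational threshold.

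\begin{thebibliography}{BMvT78}

\bibitem[ACPS09]{ACPS09} B.~Applebaum, D.~Cash, C.~Peikert, and A.~Sahai. Fast cryptographic primitives and circular-secure encryption based on hard learning problems. In \emph{CRYPTO}, 2009.

\bibitem[BBTV25]{BBTV25} K.~Bangachev, G.~Bresler, S.~Tiegel, and V.~Vaikuntanathan. Near-optimal time-sparsity trade-offs for solving noisy linear equations. In \emph{STOC}, 2025. arXiv:2411.12512.

\bibitem[BCGI18]{BCGI18} E.~Boyle, G.~Couteau, N.~Gilboa, and Y.~Ishai. Compressing vector OLE. In \emph{CCS}, 2018.

\bibitem[BFKL93]{BFKL93} A.~Blum, M.~Furst, M.~Kearns, and R.~Lipton. Cryptographic primitives based on hard learning problems. In \emph{CRYPTO}, 1993.

\bibitem[BKW03]{BKW03} A.~Blum, A.~Kalai, and H.~Wasserman. Noise-tolerant learning, the parity problem, and the statistical query model. \emph{Journal of the ACM}, 50(4):506--519, 2003.

\bibitem[BM02]{BM02} D.~Burshtein and G.~Miller. Bounds on the performance of belief propagation decoding. \emph{IEEE Transactions on Information Theory}, 48(1):112--122, 2002.

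\bibitem[BMvT78]{BMvT78} E.~Berlekamp, R.~McEliece, and H.~van Tilborg. On the inherent intractability of certain coding problems. \emph{IEEE Transactions on Information Theory}, 24(3):384--386, 1978.

\bibitem[CG24]{CG24} M.~Christ and S.~Gunn. Pseudorandom error-correcting codes. In \emph{CRYPTO}, 2024. arXiv:2402.09370.

\bibitem[FMS+07]{FMS07} J.~Feldman, T.~Malkin, R.~Servedio, C.~Stein, and M.~Wainwright. LP decoding corrects a constant fraction of errors. \emph{IEEE Transactions on Information Theory}, 53(1):82--89, 2007.

\bibitem[FWK05]{FWK05} J.~Feldman, M.~Wainwright, and D.~Karger. Using linear programming to decode binary linear codes. \emph{IEEE Transactions on Information Theory}, 51(3):954--972, 2005.

\bibitem[Gal62]{Gal62} R.~Gallager. Low-density parity-check codes. \emph{IRE Transactions on Information Theory}, 8(1):21--28, 1962. Expanded version, MIT Press, 1963.

\bibitem[GL89]{GL89} O.~Goldreich and L.~Levin. A hard-core predicate for all one-way functions. In \emph{STOC}, 1989.

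\bibitem[GL14]{GL14} B.~Ghazi and E.~Lee. LP/SDP hierarchy lower bounds for decoding random LDPC codes. arXiv:1410.4241, 2014.

\bibitem[GLSS15]{GLSS15} D.~Gavinsky, S.~Lovett, M.~Saks, and S.~Srinivasan. A tail bound for read-$k$ families of functions. \emph{Random Structures \& Algorithms}, 47(1):99--108, 2015.

\bibitem[GX15]{GX15} V.~Guruswami and P.~Xia. Polar codes: speed of polarization and polynomial gap to capacity. \emph{IEEE Transactions on Information Theory}, 61(1):3--16, 2015.

\bibitem[JLS24]{JLS24} A.~Jain, H.~Lin, and S.~Saha. A systematic study of sparse LWE. In \emph{CRYPTO}, 2024.

\bibitem[MB01]{MB01} G.~Miller and D.~Burshtein. Bounds on the maximum-likelihood decoding error probability of low-density parity-check codes. \emph{IEEE Transactions on Information Theory}, 47(7):2696--2710, 2001.

\bibitem[Pra62]{Pra62} E.~Prange. The use of information sets in decoding cyclic codes. \emph{IRE Transactions on Information Theory}, 8(5):5--9, 1962.

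\bibitem[RU08]{RU08} T.~Richardson and R.~Urbanke. \emph{Modern Coding Theory}. Cambridge University Press, 2008.

\bibitem[Sil26]{Sil26} S.~Silas. List decoding binary LDPC codes up to capacity in subexponential time. arXiv:2612.45669.

\bibitem[SS96]{SS96} M.~Sipser and D.~Spielman. Expander codes. \emph{IEEE Transactions on Information Theory}, 42(6):1710--1722, 1996.

\bibitem[Til18]{Til18} J.-P.~Tillich. The decoding failure probability of MDPC codes. In \emph{ISIT}, 2018.

\bibitem[Wor99]{Wor99} N.~Wormald. Models of random regular graphs. In \emph{Surveys in Combinatorics}, Cambridge University Press, 1999.

\end{thebibliography}

\appendix

\section{Properties of Random Wirings}\label{app:graphs}

We use the bound $\sum_{j\le y}\binom Yj\le(eY/y)^y$ for $0<y\le Y$. We also use that, for every fixed $\lambda>0$,
\begin{equation}\label{eq:sum}
\sum_{2/\lambda\le J\le Y/2}(J/Y)^{\lambda J}\ \le\ \sum_{J\ge2/\lambda}(J/Y)^2\,2^{2-\lambda J}\ =\ O_\lambda(Y^{-2}).
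\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:parity}]
Consider a member of $\mathcal S$ with $J=xND$ sockets, where $J\ge\gamma D$ and $x\le1-\gamma$. It is matched to a uniform $J$-subset of the column sockets. Call it \emph{bad} if this subset meets all columns with the same parity. There are at most $N/\gamma$ rows, and the member contains at most $J/(\gamma D)$ of them. So the number of members with $J$ sockets is at most
\begin{equation}\label{eq:count}
\min\big\{(e/x)^{J/(\gamma D)},\ 2^{(1-\gamma)N}\big\}.
\end{equation}
Fix $\lambda$ with $1+e^{-2\lambda}\le2^{\gamma/2}$, and let $D_0$ be large in terms of $\gamma$ and $\lambda$. We bound the expected number of bad members in three ranges.

\emph{Case $x\le D^{-2}$.} Here $J<N$, so a bad member meets every column evenly. Its image is then a union of $J/2$ pairs, each inside a column. This has probability at most
\[
\binom{N\binom D2}{J/2}\Big/\binom{ND}J\le(exD)^{J/2}\le(e\sqrt x)^{J/2}\le x^{J/8}.
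\]
The first term of~\eqref{eq:count} is at most $x^{-J/16}$. By~\eqref{eq:sum}, this range contributes $O(N^{-2})$.

For the other two ranges, select each column socket independently with probability $x$. Exactly $J$ sockets are selected with probability at least $1/(ND+1)$. So a member is bad with probability at most
\[
2(ND+1)\Big(\frac{1+|1-2x|^D}2\Big)^N .
\]

\emph{Case $D^{-2}<x<\lambda/D$.} There is $\lambda'>0$, depending only on $\lambda$, such that $(1+e^{-2y})/2\le e^{-\lambda'y}$ for $0\le y\le\lambda$. So the probability is at most $2(ND+1)e^{-\lambda'J}$. The first term of~\eqref{eq:count} is at most $(eD^2)^{J/(\gamma D)}\le e^{\lambda'J/2}$. Since $J>N/D\ge N^{1/3}$, this range contributes $N^{-\omega(1)}$.

\emph{Case $\lambda/D\le x\le1-\gamma$.} Now $|1-2x|^D\le e^{-2\lambda}$, so the probability is at most $2(ND+1)2^{-(1-\gamma/2)N}$. By the second term of~\eqref{eq:count}, this range contributes $2^{-\Omega(N)}$.
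\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:conn}]
If the graph is disconnected, some nonempty set $S$ of vertices with $J=xN\le N/2$ sockets has no edge leaving it. Here $J\ge t$. Fix $S$, and repeat the following step $\lceil J/8\rceil$ times: take an unexposed socket of $S$, and expose its partner or the fact that it has none. Before each step at least $7N/8$ sockets are unexposed. So the step fails to find an edge leaving $S$ with probability at most
\[
\frac{U+J}{7N/8}\le\frac87\big(N^{-0.1}+x\big)\le\frac87\big(t^{-0.1}+2^{-0.9}\big)x^{0.1}\le x^{0.1},
\]
provided that $t$ is large. Hence no edge leaves $S$ with probability at most $x^{J/80}$. There are at most $N/t$ vertices, and $S$ has at most $J/t$ of them. So there are at most $(e/x)^{J/t}\le x^{-J/160}$ choices of $S$, again for large $t$. The lemma follows from~\eqref{eq:sum}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:peel}]
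We first bound the number of checks that are close to weak at the start, and then show that the peeling does not spread far from them.

\paragraph{Repeated neighbors.}
Expose the edges of one check in turn. Each leads to a variable already seen with probability at most $dd_v/(nd_v-d)\le2d/n\le2/\sqrt n$. More than $d/10$ such repeats occur with probability at most $2^d(2/\sqrt n)^{d/10}\le n^{-3}$. So with probability $1-O(1/n)$, every check has at least $0.9d$ distinct neighbors.

\paragraph{Poor checks.}
Fix such a wiring, and reveal the roles. Call a check \emph{poor} if it has fewer than $3\theta d/4$ edges to sample variables, or if it has fewer than $t$ edges to each of more than $q/100$ classes. By the Chernoff bound, the first event has probability at most $e^{-\theta d/80}\le e^{-q}$. In the second event, some set of $q'=\lceil q/100\rceil$ classes contains fewer than $tq'$ neighbors of the check. For a fixed set of classes, this number is binomial with mean at least $0.9dq'\eps/q\ge0.9Cq'$. So the second event has probability at most $2^qe^{-Cq'/10}\le e^{-q}$. A check is therefore poor with probability at most $2e^{-q}$.

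If $q\ge3\log n$, then with probability $1-O(1/n)$ no check is poor, and nothing is deactivated. Otherwise $C\log d\le q<3\log n$, so $d\le n^{1/20}$. Let $\sigma=\lfloor m/d^4\rfloor=\Omega(n^{0.8})$. The expected number of poor checks is at most $2me^{-q}\le\sigma/4$. Changing one role changes this number by at most $d$. By the bounded differences inequality, there are at most $\sigma/2$ poor checks with probability $1-e^{-\Omega(\sqrt n)}$.

\paragraph{Spreading.}
Let $\kappa=q/100$. A check that is not poor becomes weak only after at least $\kappa$ of its edges lead to inactive variables. Suppose that there are at most $\sigma/2$ poor checks, but that $\sigma$ checks are deactivated. Let $S$ consist of the first $\sigma$ of them. At least half of these have $\kappa$ or more edges to neighbors of earlier members of $S$. So $S$ has at most $d\sigma-\kappa\sigma/2$ distinct neighbors.

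For a fixed set $S$ of $\sigma$ checks in a uniform wiring, expose its $d\sigma$ edges in turn. Each repeats a variable with probability at most $2d\sigma/n$. So there are at least $\kappa\sigma/2$ repeats with probability at most
\[
\Big(\frac{4ed^2\sigma}{\kappa n}\Big)^{\kappa\sigma/2}\le d^{-\kappa\sigma}.
\]
There are at most $(2ed^4)^\sigma$ sets $S$, and $\kappa\ge C/100$ is large. Hence no such set exists with probability at least $1-2^{-\sigma}$. In that case fewer than $\sigma$ checks are deactivated, so $|A|\ge m/2$ and $|I|\le d\sigma\le n/d^3$.

\paragraph{Remaining variables.}
By the Chernoff bound, with probability $1-O(1/n)$ there are at least $(\theta-\beta/8)n$ sample variables, and at least $\eps n/(2q)\ge Cn/(2d)>n/d^3$ variables of class $1$. So some variable of class $1$ is active, and $|L|\ge(\theta-\beta/4)n\ge m+\beta n/4$.
\end{proof}

\section{Three Decoders}\label{app:dec}

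The first two proofs apply Lemma~\ref{lem:parity} with the checks as columns and the variables as rows. Thus $N=m$ and $D=d$, and $\gamma\le\beta$ is a small constant.

\begin{proof}[Proof of Claim~\ref{cl:ml}]
Choose $p_1\in(p,1/2)$ with $h(p_1)<1-R$. With probability $1-o(1)$ the error $\zeta$ has weight at most $p_1n$. Fix such a $\zeta$. Let $\mathcal S$ consist of the supports of $\zeta+\zeta'$, over all $\zeta'\ne\zeta$ of weight at most $p_1n$. Then $|\mathcal S|\le2^{h(p_1)n}\le2^{(1-\gamma)m}$, and every member has at most a $2p_1\le1-\gamma$ fraction of the sockets. By Lemma~\ref{lem:parity}, with probability $1-o(1)$ no member is the support of a codeword. Then $\zeta$ is the unique lightest word with its syndrome.
\end{proof}

\begin{proof}[Proof of the first item of Theorem~\ref{thm:bms}]
Erase every position with $P>0$. Since $1-z(W)<1-R$, at most $(1-\gamma)m$ positions are erased with probability $1-o(1)$. Let $\mathcal S$ consist of the nonempty sets of erased positions. By Lemma~\ref{lem:parity}, with probability $1-o(1)$ no nonzero codeword is supported on the erased positions. The parity checks then determine the erased bits.
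\end{proof}

\begin{proof}[Proof of the first item of Theorem~\ref{thm:low}]
The decoder flips bit $i$ if most of the checks $\alpha$ with $H_{\alpha,i}=1$ are violated. By the argument for repeated neighbors in Appendix~\ref{app:graphs}, with probability $1-o(1)$ every variable has at least $0.8d_v$ such checks. The number of checks shared by two given variables is dominated by a binomial variable of mean at most $2d^2/n\le2$. So with probability $1-o(1)$, no two variables share more than $\log n$ checks. Fix a wiring with both properties.

Let $\zeta$ be the error. For a check $\alpha$ with $H_{\alpha,i}=1$, let $X_\alpha=(H\zeta)_\alpha+\zeta_i$. This is a sum of at most $d$ error bits other than $\zeta_i$. Since $(1-2p)^d\ge e^{-4pd}\ge d_v^{-1/4}$, it equals $1$ with probability at most $(1-d_v^{-1/4})/2$. Each error bit affects at most $\log n$ of the $X_\alpha$.

We use the following bound of~\cite{GLSS15}. Take $J$ Boolean functions of independent variables, where each variable affects at most $K$ of the functions. Their sum exceeds its mean by $\lambda J$ or more with probability at most $e^{-2\lambda^2J/K}$. With $\lambda=d_v^{-1/4}/2$, it shows that bit $i$ is decoded wrongly with probability $\exp(-\Omega(\sqrt{d_v}/\log n))$. As $d_v\ge\beta n^\mu$, a union bound over $i$ completes the proof.
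\end{proof}

\end{document}
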